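\documentclass[oneside]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{example}[theorem]{Example}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\Berk}{\mathbf{P}}
\newcommand{\Hyp}{\mathbf{H}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\hh}{\hat h_\phi}
\DeclareMathOperator{\PrePer}{PrePer}
\DeclareMathOperator{\Res}{Res}

\begin{document}

\title{Bounds for preperiodic points independent of the places of bad reduction}
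\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $K$ be a number field, $S$ a finite set of places of $K$, and $\phi$ a rational function of degree $d\geq 2$ with good reduction outside $S$. The known general bounds for the number of rational preperiodic points of $\phi$ grow with $|S|$. We prove two results which remove this dependence for all but finitely many maps. First, apart from finitely many conjugacy classes, $\phi$ has fewer than $2^{10}d$ preperiodic points in $\PP^1(K)$. Second, if the field of definition varies over all extensions of $K$ of degree at most $D$, the same holds with the bound $2^{13}d^2D^2\log_d(dD)$. Both results come with lower bounds for the canonical height. We deduce that the Uniform Boundedness Conjecture on $\PP^1$ holds, without exceptions, for maps whose bad primes lie in any sufficiently sparse infinite set. Examples show that the first bound is optimal up to the constant and that the second must grow like a power of $D$.
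\end{abstract}

\maketitle

\section{Introduction}

Consider a rational function $\phi$ of degree $d\geq 2$ over a number field $K$, with iterates $\phi^n$. A point $x\in\PP^1(K)$ is \emph{preperiodic} if its orbit $\{\phi^n(x):n\geq 0\}$ is finite, and \emph{wandering} otherwise. We write $\PrePer(\phi,K)$ for the set of preperiodic points in $\PP^1(K)$. These are the points at which the canonical height $\hh$ vanishes. We write $h(\phi)$ for the absolute logarithmic height of the vector of coefficients of $\phi$, and we put
$$h^*(\phi)=\max\{1,\ \inf\nolimits_\psi h(\psi)\},$$
where $\psi$ runs over the conjugates of $\phi$ over $\bar K$.

The set $\PrePer(\phi,K)$ is finite by a theorem of Northcott \cite{No}. The central question about its size is the conjecture of Morton and Silverman \cite{MS}, which in dimension one reads as follows.

\begin{conjecture}[Uniform Boundedness Conjecture]\label{UBC}
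For all $d\geq 2$ and $D\geq 1$ there is a constant $C(d,D)$ such that $|\PrePer(\phi,L)|\leq C(d,D)$ whenever $[L:\QQ]\leq D$ and $\phi\in L(z)$ has degree $d$.
\end{conjecture}

A companion conjecture of Silverman \cite[Conjecture 4.98]{Si} predicts that the canonical height of a rational wandering point is at least a constant multiple of the height of the conjugacy class of $\phi$. Both conjectures are open for every $d$, already over $\QQ$. For arbitrary rational functions they are known only with constants that depend on the number of places of bad reduction.

We show that any finite set $S$ of bad places, however large, can be allowed without changing the constants, at the cost of finitely many exceptional maps. Our first result concerns a fixed number field.

\begin{theorem}\label{thmA}
Let $K$ be a number field, let $S$ be a finite set of places of $K$ which includes the archimedean places, and let $d\geq 2$. There is a finite set $\cE\subset K(z)$ with the following property. Suppose that $\phi\in K(z)$ has degree $d$, has potentially good reduction outside $S$, and is not conjugate over $K$ to a member of $\cE$. Then
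$$|\PrePer(\phi,K)|<2^{10}d.$$
More precisely, fewer than $2^{10}d$ points $x\in\PP^1(K)$ satisfy $\hh(x)\leq 2^{-17}d^{-3}h^*(\phi)$.
\end{theorem}

These constants depend neither on $K$ nor on $S$. The bound is optimal up to the factor $2^{10}$, since infinitely many classes can have $2d$ preperiodic points (Example \ref{ex1}). In our second result the field varies, as it does in Conjecture \ref{UBC}. One finite exceptional set then serves for infinitely many fields.

\begin{theorem}\label{thmB}
Let $K$, $S$ and $d$ be as above, let $D\geq 1$, and put
$$B=2^{13}d^2D^2\log_d(dD).$$
There is a finite set $\cE\subset\bar K(z)$ with the following property. Suppose that $[L:K]\leq D$, and that $\phi\in L(z)$ has degree $d$ and potentially good reduction outside the places above $S$. If $\phi$ is not conjugate over $L$ to a member of $\cE$, then
\begin{enumerate}
\item[(a)] $|\PrePer(\phi,L)|\leq B$;
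\item[(b)] $\hh(x)\geq d^{-B}h^*(\phi)$ for every wandering point $x\in\PP^1(L)$.
\end{enumerate}
\end{theorem}

The proof tolerates bad reduction outside $S$. We may add a bounded number of places depending on $\phi$, and then any number of further places, provided their total contribution to the minimal resultant is not too large. The weights $\omega_w$ and the local minimal resultants $r_w^*(\phi)\geq 0$ are defined in Section \ref{prelim}. The latter vanish at places of potentially good reduction.

\begin{theorem}\label{thmC}
Let $K$, $S$, $d$ and $D$ be as above, let $t\geq 0$ and $\kappa\geq 0$, and put
$$\Theta=(1+24\kappa d^2)(d^2D^2+dt),\qquad B=2^{12}\,\Theta\log_d\Theta .$$
With this $B$, and a finite set $\cE$ depending also on $t$ and $\kappa$, Theorem \ref{thmB} remains true when the hypothesis on reduction is replaced by the following one. There is a set $S'$, consisting of the places of $L$ above $S$ and at most $t$ other places, such that
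\begin{equation}\label{hyp}
\sum_{w\notin S'}\omega_w r_w^*(\phi)\leq\kappa\sum_{w\in S'}\omega_w r_w^*(\phi).
\end{equation}
\end{theorem}

Theorem \ref{thmB} is the case $t=\kappa=0$. Taking $t>0$ leads to a bound without exceptions for a class of maps with arbitrarily many bad places. Call a prime number \emph{bad} for $\phi$ if it lies below a place at which $\phi$ does not have potentially good reduction.

\begin{corollary}\label{sparse}
There is a function $\Psi$ with the following property. Let $p_1<p_2<\cdots$ be primes with $p_{i+1}\geq\Psi(p_i)$ for all large $i$. Then Conjecture \ref{UBC} holds, for all $d$ and $D$, for the maps whose bad primes belong to $\{p_1,p_2,\dots\}$.
\end{corollary}

We do not prove Conjecture \ref{UBC} itself. Our exceptional sets come from the Subspace Theorem. They are ineffective, as is $\Psi$, and we cannot exclude that they grow with $S$.

We now compare these statements with earlier bounds. Write $s$ for the number of places of bad reduction, counting the archimedean ones. Using $S$-unit equations, Troncoso \cite{Tr} proved that
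$$|\PrePer(\phi,K)|\leq 5\cdot 2^{16sd^3}+3 .$$
Canci, Troncoso and Vishkautsan \cite{CTV} obtained a bound which is quadratic in $d$ and exponential in $s$. For polynomials, Benedetto \cite{Be} had proved the bound $O_d(s\log s)$. Yap \cite{Ya} extended it to all rational functions and to points of small height, building on work of Baker \cite{Ba}. The closest finiteness statement known to us is due to Canci \cite{Ca}: for fixed $K$ and $S$, only finitely many classes of quadratic maps with good reduction outside $S$ have a rational cycle of length greater than $3$.

Bounds independent of $s$ are known for special families or conditionally. Zhang \cite{Zh} obtained such bounds for $z^d+c$ with $d\geq 4$. Looper \cite{Lo1,Lo2} obtained them for polynomials, assuming the $abc$ conjecture or a generalization of it. Over function fields there are unconditional results of Doyle and Poonen \cite{DP} and of Ji and Xie \cite{JX}. The idea that differences of preperiodic points are almost $S$-units, which underlies Theorem \ref{thmA}, comes from Looper's work.

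The paper is organized as follows. Section \ref{prelim} collects the notation and the results we quote, and proves the local estimates for dynamical Green functions on which everything else rests. Section \ref{main} proves Theorem \ref{thmA} by applying Roth's theorem to cross-ratios. Section \ref{main2} proves Theorem \ref{thmC} and Corollary \ref{sparse}. There we attach to a set of small points a projective point of small height which, at each bad place, is very close to a coordinate hyperplane. The product formula can exploit only one such place at a time, which explains the factor $s$ in the earlier bounds. The Subspace Theorem exploits all of $S$ at once, and it replaces $s$ by the dimension of a parameter space. Section \ref{Eg} contains the examples.

\section{Preliminaries}\label{prelim}

\subsection{Notation and definitions}

\begin{notation}
For a number field $L$ and a place $w$ of $L$ we write:

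$|\cdot|_w$ for the absolute value extending the usual real or $p$-adic absolute value of $\QQ$;

$\omega_w=[L_w:\QQ_w]/[L:\QQ]$, so that $\sum_w\omega_w\log|z|_w=0$ for $z\in L^*$;

$\CC_w$ for the completion of an algebraic closure of $L_w$;

$\|\cdot\|_w$ for the maximum norm of a vector, or of the coefficients of a pair of polynomials;

$h(z)=\sum_w\omega_w\log\|z\|_w$ for the height of a point of projective space.
\end{notation}

In the next three definitions the ground field is $\CC$ or a complete algebraically closed non-archimedean field. We add a subscript $w$ when it is $\CC_w$. A lift of $\phi$ is a pair $F=(F_0,F_1)$ of binary forms of degree $d$ which defines $\phi$. Lifts of points are written $\tilde x=(x_0,x_1)$, and $\tilde x\wedge\tilde y=x_0y_1-x_1y_0$.

\begin{definition}
The logarithmic distance between distinct points and the logarithmic resultant of $\phi$ are
$$\delta(x,y)=\log\frac{\|\tilde x\|\,\|\tilde y\|}{|\tilde x\wedge\tilde y|},\qquad r(\phi)=\log\frac{\|F\|^{2d}}{|\Res F|}.$$
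We put $r^*(\phi)=\max\{0,\inf_\psi r(\psi)\}$, where $\psi$ runs over the conjugates of $\phi$. In the non-archimedean case $\delta$ and $r$ are nonnegative, and $\phi$ has \emph{potentially good reduction} if $r(\psi)=0$ for some conjugate $\psi$.
\end{definition}

\begin{definition}
Let $H_F(z)=\lim_{k\to\infty}d^{-k}\log\|F^k(z)\|$. The \emph{Green function} of $\phi$ is
$$g(x,y)=-\log|\tilde x\wedge\tilde y|+H_F(\tilde x)+H_F(\tilde y)-\frac{\log|\Res F|}{d(d-1)}\qquad(x\neq y).$$
For a finite set $Y$ with at least two points, $g(Y)$ is the average of $g(x,y)$ over pairs of distinct points of $Y$.
\end{definition}

\begin{definition}\label{defell}
For four distinct points $x_1,\dots,x_4$, write $[ij]=\tilde x_i\wedge\tilde x_j$ and
$$A_1=[12][34],\qquad A_2=[13][42],\qquad A_3=[14][23].$$
Then $A_1+A_2+A_3=0$. We put $\ell(x_1,\dots,x_4)=\log(\max_i|A_i|/\min_i|A_i|)$. For a finite set $X$ with at least four points, $\ell(X)$ is the average of $\ell$ over the four-element subsets of $X$.
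\end{definition}

The functions $g$ and $\ell$ do not depend on the lifts or on the coordinate on $\PP^1$.

\subsection{Results from diophantine geometry and arithmetic dynamics}

Our diophantine input is the following theorem; see \cite[Theorem 7.2.2]{BG}.

\begin{theorem}[Schmidt, Schlickewei]\label{subspace}
For each $v\in S$ let $L_{v,1},\dots,L_{v,a}$ be linearly independent linear forms in $a$ variables over $K$, and let $\varepsilon>0$. Then all $z\in\PP^{a-1}(K)$ outside finitely many hyperplanes defined over $K$ satisfy
$$\sum_{v\in S}\omega_v\sum_{i=1}^a\log\frac{\|z\|_v}{|L_{v,i}(z)|_v}\leq(a+\varepsilon)h(z).$$
\end{theorem}

We use it through a special case of results of Corvaja and Zannier \cite{CZ} and Evertse and Ferretti \cite{EF}. What matters is that the coefficient of the height involves neither $|S|$ nor the dimension of the ambient space. We include the short proof.

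\begin{corollary}\label{EF}
Let $W$ be a closed subset of a projective space, defined over $K$ and of dimension at most $k$, and let $\varepsilon>0$. Every $Q\in W(K)$ with nonzero coordinates $Q_i$ satisfies
$$\sum_{v\in S}\omega_v\log\frac{\max_i|Q_i|_v}{\min_i|Q_i|_v}\leq(k+1+\varepsilon)h(Q)+O(1),$$
where the implied constant does not depend on $Q$.
\end{corollary}

\begin{proof}
We argue by induction on $k$, the case $k=0$ being trivial. We may assume that $W$ is irreducible over $K$, has dimension $k\geq1$, and lies in no coordinate hyperplane. Let $R_m$ be the part of degree $m$ of its homogeneous coordinate ring, and let $a_m=\dim R_m$. Evaluating a basis of $R_m$ at $Q$ gives a point $z$ with $\log\|z\|_v=m\log\|Q\|_v+O(1)$ and $h(z)=mh(Q)+O(1)$.

For each coordinate $X_i$, choose a basis of $R_m$ adapted to the filtration by the subspaces $X_i^jR_{m-j}$. Its members are divisible by powers of $X_i$ whose exponents add up to
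$$u_m=\sum_{j=1}^m a_{m-j}\sim\frac{m\,a_m}{k+1}\qquad(m\to\infty).$$
At $v\in S$ use the basis attached to a coordinate for which $|Q_i|_v$ is minimal. Only finitely many systems of linear forms arise in this way. By Theorem \ref{subspace}, outside a proper closed subset of $W$, the left side of the asserted inequality is at most $u_m^{-1}(a_m+1)m\,h(Q)+O(1)$. Take $m$ large, and apply the induction hypothesis to the closed subset.
\end{proof}

The facts in the rest of this subsection can be found in \cite[Chapters 9 and 10]{BR}. If $\|F\|=1$, then
$$-r(\phi)-c\leq\log\|F(z)\|-d\log\|z\|\leq c,$$
where $c=0$ in the non-archimedean case and $c$ depends only on $d$ over $\CC$. By telescoping, for all $k\geq0$,
\begin{equation}\label{escape}
-\frac{r(\phi)+c}{d^k(d-1)}\leq H_F(z)-d^{-k}\log\|F^k(z)\|\leq\frac{c}{d^k(d-1)}.
\end{equation}
Over a number field, the product formula gives
\begin{equation}\label{global}
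\sum_w\omega_wg_w(x,y)=\hh(x)+\hh(y).
\end{equation}

Now let $\KK$ be an algebraically closed field, complete for a nontrivial non-archimedean absolute value, and let $\phi\in\KK(z)$ have degree $d$. The Berkovich projective line $\Berk$ is a compact tree. Let $\lambda$ be the length measure on segments of $\Hyp=\Berk\setminus\PP^1(\KK)$. By a \emph{closed disc} with boundary point $\xi\in\Hyp$ we mean the complement of a component of $\Berk\setminus\{\xi\}$. Let $\mu$ be the canonical probability measure of $\phi$, which gives no mass to any point of $\PP^1(\KK)$.

\begin{theorem}[see \cite{BR}]\label{berk}
With preimages counted according to the local degree $\deg_\xi\phi$, the following hold.
\begin{enumerate}
\item[(a)] For every Borel set $A$ we have $d\cdot\mu(A)=\int\#(\phi^{-1}(y)\cap A)\,d\mu(y)$.
\item[(b)] The image of a closed disc with boundary point $\xi$ is either $\Berk$ or a closed disc with boundary point $\phi(\xi)$. In the second case every point of the image has $\deg_\xi\phi$ preimages in the disc.
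\item[(c)] Along a segment, away from finitely many points, $\phi$ multiplies lengths by its local degree.
\item[(d)] Fix any base point $\zeta\in\Hyp$, and let $j(x,y)$ be the length of $[\zeta,x]\cap[\zeta,y]$. The function $U(x)=\int j(x,y)\,d\mu(y)$ is continuous on $\Berk$, and with $V=\int U\,d\mu$ we have
$$g(x,y)=j(x,y)-U(x)-U(y)+V.$$
If $\zeta$ is the Gauss point, then $j=\delta$ on $\PP^1(\KK)$.
\end{enumerate}
\end{theorem}

\subsection{Main propositions}

We keep $\KK$ and $\phi$ as above, and we take the base point $\zeta$ to be a \emph{barycenter} of $\mu$ in the sense of Rivera-Letelier. This means that every component of $\Berk\setminus\{\zeta\}$ has mass at most $1/2$. To see that one exists, note that the closed discs of mass greater than $1/2$ meet pairwise. Being compact subtrees, they have a common point. By inner regularity this point is a barycenter, and it lies in $\Hyp$ because points of $\PP^1(\KK)$ have no mass.

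For $\xi\in\Hyp\setminus\{\zeta\}$ put
$$\cB(\xi)=\{x\in\Berk:\xi\in[\zeta,x]\},\qquad m(\xi)=\mu(\cB(\xi))\leq\tfrac12 .$$
Any two of the closed discs $\cB(\xi)$ are nested or disjoint. Hence, for each positive integer $k$, the set $\{m\geq1/k\}$ is covered by $k$ segments starting at $\zeta$. So $E_0=\{m>0\}$ is a countable union of segments, and we may define on it the measure $\theta=m\,d\lambda$. By Tonelli's theorem,
\begin{equation}\label{UV}
U(x)=\theta([\zeta,x]),\qquad V=\int m^2\,d\lambda .
\end{equation}
We measure the bad reduction of $\phi$ by
$$M=\theta(\Gamma),\qquad\text{where }\Gamma=\{\xi:m(\xi)\geq1/(2d)\}.$$
This number is finite, because
\begin{equation}\label{MV}
\frac{M}{2d}\leq\int_\Gamma m^2\,d\lambda\leq V.
\end{equation}

\begin{lemma}\label{rays}
We have $U\leq2M$ on $\Berk$. If $Y\subset\PP^1(\KK)$ has $n$ points, then
$$\theta\Big(\bigcup_{x\in Y}[\zeta,x]\Big)\leq(\lceil\log_dn\rceil+2)M.$$
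\end{lemma}

\begin{proof}
Suppose that $m(\xi)<1/(2d)$. By Theorem \ref{berk}(a), the image of $\cB(\xi)$ has mass less than $1/2$. It is therefore a closed disc with boundary point $\phi(\xi)$. Its complement is connected and has mass greater than $1/2$, so it contains $\zeta$. Thus parts (a) and (b) of Theorem \ref{berk} give
$$\phi(\cB(\xi))=\cB(\phi(\xi)),\qquad m(\phi(\xi))=\frac{d\cdot m(\xi)}{\deg_\xi\phi},$$
and $\xi$ is the only preimage of $\phi(\xi)$ in $\cB(\xi)$. Consequently, for every $x\in\Berk$, the map $\phi$ sends $[\zeta,x]\cap(E_0\setminus\Gamma)$ injectively into $[\zeta,\phi(x)]\cap E_0$. By Theorem \ref{berk}(c) the local degrees cancel, so on this segment $\phi$ multiplies $\theta$ by exactly $d$.

For $i\geq1$ let $E_i$ be the set of $\xi\in E_0\setminus\Gamma$ with $\phi(\xi)\in E_{i-1}$. By induction,
\begin{equation}\label{decay}
\theta([\zeta,x]\cap E_i)\leq d^{-i}\sup U .
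\end{equation}
The case $i=1$ gives $\sup U\leq M+d^{-1}\sup U$. Since $U$ is bounded, $U\leq2M$.

Put $\Gamma_i=E_i\setminus E_{i+1}$, so that $\Gamma_0=\Gamma$. For $i\geq1$, cut $\Gamma_i$ into countably many disjoint pieces, each contained in a segment starting at $\zeta$. The map $\phi$ multiplies the measure of each piece by $d$, and it maps $\Gamma_i$ into $\Gamma_{i-1}$ at most $d$-to-one. Hence $\theta(\Gamma_i)\leq\theta(\Gamma_{i-1})\leq M$. With $J=\lceil\log_dn\rceil$, the part of our union outside $E_J$ has measure at most $JM$. By \eqref{decay}, the part inside $E_J$ has measure at most $2Mnd^{-J}\leq2M$.
\end{proof}

From now on we write $\beta(n)=2\lceil\log_dn\rceil+4$. Part (c) of the next proposition is a form of Baker's inequality \cite{Ba}. For our purposes it is important that the same number $M$ controls the loss in (c) and the gains in (d) and (e).

\begin{proposition}\label{local}
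The number $M$ satisfies $0\leq M\leq8r^*(\phi)$, and the following statements hold, all points being taken in $\PP^1(\KK)$.
\begin{enumerate}
\item[(a)] $r^*(\phi)\leq3d^2M$.
\item[(b)] $g(x,y)\geq-4M$ for all $x\neq y$.
\item[(c)] $g(Y)\geq-\beta(n)M/n$ for every set $Y$ of $n\geq2$ points.
\item[(d)] Every set of $3n$ points, where $n\geq2$, has a partition into sets $X_1,X_2,X_3$ of $n$ points each with
$$g(X_1)+g(X_2)+g(X_3)\geq\frac{M}{2d}-\frac{3\beta(n)M}{n}.$$
\item[(e)] Every set $X$ of $N=2^{10}d$ points satisfies $g(X)+\frac{2}{25}\ell(X)\geq M/N$.
\end{enumerate}
\end{proposition}

\begin{proof}
We first compare $M$ with the resultant. Choose any coordinate on $\PP^1$ and a lift with $\|F\|=1$, and write $r=r(\phi)$. Let $m_0$, $U_0$, $V_0$ be defined like $m$, $U$, $V$, but with the Gauss point $\zeta_0$ as base point. Put $u(x)=H_F(\tilde x)-\log\|\tilde x\|$. Comparing the definition of $g$ with Theorem \ref{berk}(d), we find that on $\PP^1(\KK)$
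\begin{equation}\label{uU}
u=-U_0+\frac{V_0}{2}-\frac{r}{2d(d-1)}.
\end{equation}
By \eqref{escape} we have $u\geq-r/(d-1)$. Hence $U_0\leq V_0/2+r/(d-1)$, on all of $\Berk$ by continuity. Integrating gives $V_0\leq2r/(d-1)$. Now $m_0=m$ off $[\zeta,\zeta_0]$, while $m_0\geq1-m\geq m$ in the interior of that segment. So $V\leq V_0$, and \eqref{MV} gives $M\leq4dr/(d-1)\leq8r$. As the coordinate was arbitrary, $M\leq8r^*(\phi)$.

Part (a). Given $\varepsilon>0$, choose the coordinate so that $\zeta_0$ is within distance $\varepsilon$ of $\zeta$. By Lemma \ref{rays}, both $U_0$ and $V_0$ lie between $0$ and $2M+\varepsilon$. Choose $x$ with $\|F(\tilde x)\|=\|\tilde x\|=1$. Then $u(\phi(x))=d\cdot u(x)$, and \eqref{uU} becomes
$$r=d(d-1)V_0+2d\,U_0(\phi(x))-2d^2U_0(x)\leq d(d+1)(2M+\varepsilon).$$
Let $\varepsilon\to0$ and note that $2d(d+1)\leq3d^2$.

Part (b) follows from Theorem \ref{berk}(d) and Lemma \ref{rays}.

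Part (c). Let $a=a(\xi)$ be the number of points of $Y$ in $\cB(\xi)$. Averaging the formula of Theorem \ref{berk}(d) and using \eqref{UV}, we obtain
$$g(Y)=\int\Big(\frac{a(a-1)}{n(n-1)}-\frac{2am}{n}+m^2\Big)d\lambda .$$
Let $q_Y$ be this integrand, increased by $2m/n$ at the points where $a\geq1$. Put $\nu=\max\{a-1,0\}/n$. Since $a(a-1)/(n(n-1))\geq\nu^2$, we have
$$q_Y\geq(\nu-m)^2\geq0 .$$
The set where $a\geq1$ is contained in the union of the segments $[\zeta,x]$ with $x\in Y$. Lemma \ref{rays} therefore gives
\begin{equation}\label{master}
g(Y)\geq\int_\Gamma q_Y\,d\lambda-\frac{\beta(n)M}{n},
\end{equation}
which implies (c).

Part (d). The discs $\cB(\xi)$ cut out nested or disjoint subsets of the given set. We can therefore order its $3n$ points so that all these subsets are intervals. Let $X_1,X_2,X_3$ be the three consecutive blocks of length $n$. An interval either misses one of the blocks or contains the middle one. If $\cB(\xi)$ misses $X_i$, then $q_{X_i}(\xi)=m^2$. If it contains $X_2$, then $q_{X_2}(\xi)\geq(1-m)^2\geq m^2$. Thus $q_{X_1}+q_{X_2}+q_{X_3}\geq m^2$, and we conclude by \eqref{master} and \eqref{MV}.

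Part (e). Take four points as in Definition \ref{defell}. Up to a common summand, the numbers $-\log|A_i|$ are $j(x_1,x_2)+j(x_3,x_4)$ and the analogous sums for the other two pairings. A point $\xi$ contributes equally to the three sums unless $\cB(\xi)$ contains exactly two of the four points. In that case it contributes only to the corresponding pairing, which is the same for all such $\xi$. So $\ell(x_1,\dots,x_4)$ is the length of the set of these $\xi$. With the notation of (c) for $Y=X$, it follows that
$$\ell(X)=\int p\,d\lambda,\qquad p=\frac{6a(a-1)(N-a)(N-a-1)}{N(N-1)(N-2)(N-3)}.$$
Let $\xi\in\Gamma$. If $|\nu-m|\geq m/2$, then $q_X\geq m^2/4$. Otherwise $m/2<\nu<3m/2\leq3/4$. Then $\nu(1-\nu)\geq3m/8$ by concavity, and $1-\nu-2/N\geq\frac{9}{10}(1-\nu)$. Hence
$$p\geq6\nu^2\Big(1-\nu-\frac2N\Big)^2\geq6\cdot\frac{81}{100}\cdot\frac{9}{64}\,m^2\geq\frac23m^2 .$$
In both cases $q_X+\frac{2}{25}p\geq\frac{4}{75}m^2$. Since $\beta(N)\leq26$, inequalities \eqref{master} and \eqref{MV} give
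\[
g(X)+\frac{2}{25}\ell(X)\geq\Big(\frac{2048}{75}-26\Big)\frac MN\geq\frac MN .\qedhere
\]
\end{proof}

We transfer these estimates to $\CC$ by degeneration along an ultrafilter. This technique is due to Luo \cite{Lu} and Favre and Gong \cite{FG}, and Yap \cite{Ya} applied it to Green functions. We say that an inequality holds \emph{with error $e$} if it becomes true when $e$ is added to the side asserted to be larger.

\begin{corollary}\label{arch}
Given $d$, $k$ and $\varepsilon>0$, there is a constant $C$ with the following property. Let $\phi\in\CC(z)$ have degree $d$, let $Z\subset\PP^1(\CC)$ have at most $k$ points, and put
$$\tau=1+|r(\phi)|+\sum_{x\neq y\in Z}|\delta(x,y)|.$$
Then there is a number $M\geq0$ for which statements \textup{(a)--(e)} of Proposition \ref{local} hold with error $\varepsilon\tau+C$, all points being taken in $Z$.
\end{corollary}

\begin{proof}
Suppose not, and let $(\phi_i,Z_i)$ be a counterexample for $C=i$. We may assume that the sets $Z_i$ have the same size, and we number their points. By \eqref{escape}, the choice $M=0$ gives all the statements with error $O(\tau_i)$. Hence $\tau_i\to\infty$.

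Fix a nonprincipal ultrafilter, along which all limits will be taken. On the ring of complex sequences $(z_i)$ with $|z_i|^{1/\tau_i}$ bounded, put $|(z_i)|=\lim|z_i|^{1/\tau_i}$. The quotient by the sequences of absolute value zero is an algebraically closed field with a nontrivial non-archimedean absolute value. Let $\KK$ be its completion. Choose lifts of norm one of $\phi_i$ and of the points of $Z_i$. By the definition of $\tau_i$, they define a map $\phi\in\KK(z)$ of degree $d$ and distinct points of $\PP^1(\KK)$.

For corresponding points we have $\ell_i/\tau_i\to\ell$. We also have $g_i/\tau_i\to g$, because \eqref{escape} approximates $H_{F_i}/\tau_i$ by a fixed iterate, uniformly in $i$. Finally, every element of $\mathrm{GL}_2(\KK)$ is approximated by sequences of complex matrices, so $\lim r^*(\phi_i)/\tau_i\leq r^*(\phi)$. Let $M$ be the number attached to $\phi$ by Proposition \ref{local}. Only finitely many inequalities are involved. Hence $\tau_iM$ satisfies all of them for $(\phi_i,Z_i)$, with error $\varepsilon\tau_i$, for every $i$ in some member of the ultrafilter. This is a contradiction.
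\end{proof}

We now put the places together. Fix $d$ and an integer $N\geq2d+1$.

\begin{definition}
A \emph{marked map} is a triple $(L,\phi,X)$, where $L$ is a number field, $\phi\in L(z)$ has degree $d$, and $X\subset\PP^1(L)$ is a set of $N$ points containing $0$, $1$ and $\infty$. We put
$$T=h(\phi),\qquad\eta=\max_{x\in X}\hh(x).$$
\end{definition}

\begin{proposition}\label{adelic}
Consider a sequence of marked maps with $T\to\infty$ and $\eta\leq T$. For each term and each place $w$ of $L$ there are numbers $M_w,e_w\geq0$ with the following properties.
\begin{enumerate}
\item[(i)] Statements \textup{(a)--(e)} of Proposition \ref{local} hold at $w$, with the number $M_w$ and error $e_w$, for points in $X\cup\phi(X)$.
\item[(ii)] At finite places, $e_w=0$ and $M_w\leq8r_w^*(\phi)$. Moreover $\sum_w\omega_we_w=o(T)$.
\item[(iii)] The sum $\mathcal M=\sum_w\omega_wM_w$ satisfies
$$T\leq17d^2\eta+60d^2\mathcal M+o(T).$$
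\end{enumerate}
\end{proposition}

\begin{proof}
Use Proposition \ref{local} at the finite places, and Corollary \ref{arch} with $Z=X\cup\phi(X)$ at the infinite ones. We have
$$\sum_w\omega_wr_w(\phi)=2dT,\qquad\sum_w\omega_w\delta_w(x,y)=h(x)+h(y).$$
The numbers $r_w$ and $\delta_w$ are nonnegative at finite places and bounded below at infinite places. Summing \eqref{escape} gives $\hh-h=O(T)$, so the points of $Z$ have height $O(T)$. Hence $\sum_{w\mid\infty}\omega_w\tau_w=O(T)$. Letting $\varepsilon$ tend to zero slowly enough along the sequence, we get (i) and (ii).

For distinct $x,y\in Z$, statement (b) and \eqref{global} give
$$\sum_w\omega_w|g_w(x,y)|\leq\hh(x)+\hh(y)+8\mathcal M+o(T).$$
If $y\in Z\setminus\{0,1,\infty\}$, then $\log|y|_w=g_w(y,\infty)-g_w(y,0)+g_w(1,0)-g_w(1,\infty)$. Since $2h(y)=\sum_w\omega_w\big|\log|y|_w\big|$, we deduce that
\begin{equation}\label{hy}
h(y)\leq\hh(y)+3\eta+16\mathcal M+o(T).
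\end{equation}
This also holds trivially for $y=0,1,\infty$.

Choose $2d+1$ points $x\in X$. The conditions $G(\tilde x)\wedge\widetilde{\phi(x)}=0$ are linear equations in the $2d+2$ coefficients of a pair $G$ of forms of degree $d$. If $G$ is a solution, the form $F\wedge G$ of degree $2d$ has $2d+1$ zeros, so $G$ is a scalar multiple of $F$. Thus the coefficients of $F$ are proportional to the maximal minors of the system, and
$$T\leq\sum_x\big(d\cdot h(x)+h(\phi(x))\big)+O(1).$$
By \eqref{hy} and $\hh(\phi(x))\leq d\eta$, this is at most $(2d+1)\big((5d+3)\eta+16(d+1)\mathcal M\big)+o(T)$, which gives (iii).
\end{proof}

\section{Proof of Theorem \ref{thmA}}\label{main}

The following lemma says that the places outside $S$ must contribute a definite amount to the Green function.

\begin{lemma}\label{roth}
Let $\phi\in K(z)$ have potentially good reduction outside $S$, and let $X\subset\PP^1(K)$ be a finite set with at least four points. Then
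$$\sum_{v\notin S}\omega_vg_v(X)\geq\frac{2}{25}\sum_{v\in S}\omega_v\ell_v(X)-O(1),$$
where the implied constant depends only on $K$ and $S$.
\end{lemma}

\begin{proof}
By averaging we may assume that $X$ has four points. Let $A=[A_1:A_2:A_3]$ be as in Definition \ref{defell}. Corollary \ref{EF} for the line $A_1+A_2+A_3=0$, which is a case of Roth's theorem, gives
$$\sum_{v\in S}\omega_v\ell_v(X)\leq\frac{81}{40}h(A)+O(1).$$
The two largest of the numbers $|A_i|_v$ are equal at a finite place, and they differ by a factor of at most $2$ at an infinite place. So the product formula gives $\sum_v\omega_v\ell_v(X)\geq3h(A)-\log2$. Therefore
$$\sum_{v\notin S}\omega_v\ell_v(X)\geq\frac{39}{40}h(A)-O(1)\geq\frac{12}{25}\sum_{v\in S}\omega_v\ell_v(X)-O(1).$$
Let $v\notin S$, and compute in a coordinate over $\CC_v$ in which $r_v(\phi)=0$. Then $g_v=\delta_v$ by \eqref{escape}. With lifts of norm one we have $|A_i|_v\leq1$, and hence $\ell_v(X)\leq-\log|A_1A_2A_3|_v=6g_v(X)$. The lemma follows.
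\end{proof}

\begin{proof}[Proof of Theorem \ref{thmA}]
Put $N=2^{10}d$. Suppose that $\phi$ has potentially good reduction outside $S$ and has $N$ rational points of canonical height at most $2^{-17}d^{-3}h^*(\phi)$. After a conjugation over $K$ we obtain a marked map $(K,\phi,X)$ with
$$\eta\leq2^{-17}d^{-3}\max\{1,T\}.$$
It suffices to prove that $T$ is bounded on these marked maps. Northcott's theorem then leaves finitely many $\phi$, and we let $\cE$ be the set of them.

Suppose that $T\to\infty$ along a sequence, and apply Proposition \ref{adelic}. We have $M_v=0$ for $v\notin S$. By \eqref{global}, Lemma \ref{roth} and statement (e),
$$2\eta\geq\sum_v\omega_vg_v(X)\geq\sum_{v\in S}\omega_v\Big(g_v(X)+\frac{2}{25}\ell_v(X)\Big)-O(1)\geq\frac{\mathcal M}{N}-o(T).$$
Substituting in Proposition \ref{adelic}(iii), we get
$$T\leq(17d^2+120\cdot2^{10}d^3)\eta+o(T)\leq\frac{121}{128}T+o(T),$$
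which is impossible.
\end{proof}

This argument does not extend to varying fields. Corollary \ref{EF} concerns a fixed field, and the unit equation $x+y=1$ has infinitely many solutions of bounded degree. In the next section we replace cross-ratios by a construction that survives taking norms.

\section{Proof of Theorem \ref{thmC} and Corollary \ref{sparse} using the Subspace Theorem}\label{main2}

Assume the notation of Theorem \ref{thmC}, and put
$$\Lambda=\log_d\Theta\geq2,\qquad n=\lceil1000\,\Theta\Lambda\rceil,\qquad N=3n,\qquad\beta=\beta(n).$$
We have $\log_dn\leq10+2\Lambda$, so $\beta\leq26+4\Lambda\leq17\Lambda$. Also $B-N\geq1096\,\Theta\Lambda-3\geq15+\Lambda$. Hence
\begin{equation}\label{numerics}
\frac{24\,\Theta\beta}{n}\leq\frac12,\qquad d^{B-N}\geq2^{13}d^2\Theta .
\end{equation}

Call a marked map $(L,\phi,X)$ \emph{admissible} if $[L:K]\leq D$ and the points $x_1,\dots,x_N$ of $X$ can be numbered so that one of the following holds:
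\begin{enumerate}
\item[(1)] $x_{i+1}=\phi(x_i)$ for $1\leq i<N$;
\item[(2)] the orbit of each $x_i$ has fewer than $N$ points.
\end{enumerate}
The purpose of this definition is that admissible marked maps depend on at most $2d+2$ parameters, however large $N$ is.

\begin{proposition}\label{key}
Consider a sequence of admissible marked maps with $T\to\infty$ and $\eta\leq T$, and let $M_w$ and $\mathcal M$ be as in Proposition \ref{adelic}. For each term let $S'$ consist of the places of $L$ above $S$ and at most $t$ other places. Then
$$\sum_{w\in S'}\omega_wM_w\leq24(d^2D^2+dt)\Big(2\eta+\frac{\beta\mathcal M}{n}\Big)+o(T).$$
\end{proposition}

\begin{proof}
Let $\pi$ run over the partitions of $\{1,\dots,N\}$ into three blocks of size $n$. Each $\pi$ divides $X$ into sets $X_1,X_2,X_3$. For a place $w$ of $L$ and a place $v$ of $K$, put
$$G_w(\pi)=\sum_{i=1}^3g_w(X_i)+\frac{3\beta M_w}{n}+3e_w,\qquad G^v(\pi)=\sum_{w\mid v}\omega_wG_w(\pi).$$
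By statements (c) and (d),
\begin{equation}\label{G}
G_w(\pi)\geq0\ \text{ for all }\pi,\qquad\max_\pi G_w(\pi)\geq\frac{M_w}{2d}.
\end{equation}
By \eqref{global}, the sum $E=\sum_vG^v(\pi)$ does not depend on $\pi$, and
\begin{equation}\label{E}
E=\frac2n\sum_{x\in X}\hh(x)+\frac{3\beta\mathcal M}{n}+3\sum_w\omega_we_w\leq3\Big(2\eta+\frac{\beta\mathcal M}{n}\Big)+o(T).
\end{equation}

We now realize the numbers $G^v(\pi)$ by the coordinates of a $K$-rational point. Choose lifts $\tilde x_i\in L^2$ and put
$$P_\pi=\prod_{(i,j)}\tilde x_i\wedge\tilde x_j,\qquad Q_\pi=N_{L/K}(P_\pi)\in K^*,$$
where $(i,j)$ runs over the ordered pairs of distinct indices in the same block of $\pi$. Every $P_\pi$ has degree $2(n-1)$ in each $\tilde x_i$. Thus the projective points $(P_\pi)_\pi$ and $Q=(Q_\pi)_\pi$ do not depend on the lifts. For the same reason, the definition of $g_w$ shows that $\log|P_\pi|_w+n(n-1)G_w(\pi)$ does not depend on $\pi$. Writing $b=[L:K]\,n(n-1)$, we obtain
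$$\omega_v\log|Q_\pi|_v=b\,(c_v-G^v(\pi))$$
with numbers $c_v$ independent of $\pi$. The product formula gives $\sum_vc_v=E$. Therefore
\begin{equation}\label{hQ}
h(Q)=b\Big(E-\sum_v\min_\pi G^v(\pi)\Big).
\end{equation}

Let $\mathcal V$ be the set of tuples $(\phi,x_1,\dots,x_N)$ over $\bar K$, with $\phi$ of degree $d$ and the $x_i$ distinct, that satisfy (1) or (2). It is a quasi-projective algebraic set defined over $\QQ$. Maps of degree $d$ depend on $2d+1$ parameters. In case (1) the tuple is determined by $\phi$ and $x_1$, and in case (2) there are finitely many tuples for each $\phi$. So $\dim\mathcal V\leq2d+2$.

For $1\leq e\leq D$, multiplying the coordinates $P_\pi$ of $e$ tuples defines a morphism from $\mathcal V^e$ to projective space. Let $W$ be the union of the closures of the images. It is defined over $\QQ$, does not vary along our sequence, and has dimension at most $D(2d+2)$. The conjugates over $K$ of our tuple lie in $\mathcal V$, so $Q\in W(K)$.

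Apply Corollary \ref{EF} with $\varepsilon=1$, and note that $D(2d+2)+2\leq4dD$. After division by $b$, and in view of \eqref{hQ}, it reads
$$\sum_{v\in S}\Big(\max_\pi G^v(\pi)-\min_\pi G^v(\pi)\Big)\leq4dD\Big(E-\sum_v\min_\pi G^v(\pi)\Big)+O(1).$$
All the minima are nonnegative, so
$$\sum_{v\in S}\max_\pi G^v(\pi)\leq4dDE+O(1).$$
At most $D$ places of $L$ lie above each $v$. Hence \eqref{G} gives
$$\max_\pi G^v(\pi)\geq\max_{w\mid v}\frac{\omega_wM_w}{2d}\geq\frac{1}{2dD}\sum_{w\mid v}\omega_wM_w .$$
The places above $S$ therefore contribute at most $8d^2D^2E+O(1)$ to $\sum_{w\in S'}\omega_wM_w$. For each of the other places of $S'$, we have $\omega_wG_w(\pi)\leq E$ for all $\pi$, so $\omega_wM_w\leq2dE$ by \eqref{G}. The total is at most $8(d^2D^2+dt)E+O(1)$, and \eqref{E} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thmB} and \ref{thmC}]
It is enough to prove Theorem \ref{thmC}. Suppose that $\phi\in L(z)$ satisfies \eqref{hyp} and that conclusion (a) or (b) fails. We choose a set $X$ of $N$ points as follows.

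\textbf{Case 1:} $|\PrePer(\phi,L)|>B$. If some orbit in $\PrePer(\phi,L)$ has at least $N$ points, let $X$ consist of its first $N$ points. Otherwise let $X$ be any $N$ points of $\PrePer(\phi,L)$. In both situations $\eta=0$.

\textbf{Case 2:} some wandering point $x\in\PP^1(L)$ has $\hh(x)<d^{-B}h^*(\phi)$. Let $X=\{x,\phi(x),\dots,\phi^{N-1}(x)\}$. Then $\eta\leq d^{N-B}h^*(\phi)$.

Conjugate over $L$ so that $X$ contains $0$, $1$ and $\infty$. This does not affect \eqref{hyp}. By \eqref{numerics} we obtain in either case an admissible marked map with
$$\eta\leq\frac{\max\{1,T\}}{2^{13}d^2\Theta}.$$
Since the degree of $L$ is bounded, Northcott's theorem reduces us to showing that $T$ is bounded on these marked maps.

Suppose that $T\to\infty$ along a sequence. By Proposition \ref{adelic}(ii), hypothesis \eqref{hyp} and statement (a) of Proposition \ref{local},
$$\sum_{w\notin S'}\omega_wM_w\leq8\kappa\sum_{w\in S'}\omega_wr_w^*(\phi)\leq24\kappa d^2\sum_{w\in S'}\omega_wM_w+o(T).$$
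Together with Proposition \ref{key} and \eqref{numerics}, this gives
$$\mathcal M\leq24\,\Theta\Big(2\eta+\frac{\beta\mathcal M}{n}\Big)+o(T)\leq48\,\Theta\eta+\frac{\mathcal M}{2}+o(T).$$
Thus $\mathcal M\leq96\,\Theta\eta+o(T)$. Proposition \ref{adelic}(iii) now yields
$$T\leq(17+5760\,\Theta)d^2\eta+o(T)\leq\frac34T+o(T),$$
which is impossible.
\end{proof}

\begin{proof}[Proof of Corollary \ref{sparse}]
For an integer $y\geq2$, apply Theorem \ref{thmC} with $K=\QQ$, with $S$ consisting of $\infty$ and the primes up to $y$, and with $\kappa=0$ and $t=D$. Let $\cE_y$ be the union of the resulting exceptional sets over all $d,D\leq y$. It is finite. Choose $\Psi(y)$ larger than every bad prime of every member of $\cE_y$.

Fix $d$ and $D$. Choose $i_0$ such that $p_{i_0}\geq\max\{d,D\}$ and $p_{i+1}\geq\Psi(p_i)$ for all $i\geq i_0$. Let $[L:\QQ]\leq D$, and let $\phi\in L(z)$ have degree $d$ and all its bad primes in the sequence. Let $i\geq i_0$ be minimal such that these primes are at most $p_{i+1}$. At most $D$ places of $L$ lie above $p_{i+1}$, so Theorem \ref{thmC} applies to $\phi$ with $y=p_i$. Either $|\PrePer(\phi,L)|\leq B$, where $B$ depends only on $d$ and $D$, or $\phi$ is conjugate over $L$ to a member of $\cE_{p_i}$.

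In the second case the bad primes of $\phi$ are smaller than $\Psi(p_i)\leq p_{i+1}$, hence at most $p_i$. Minimality forces $i=i_0$. By Northcott's theorem, each of the finitely many members of $\cE_{p_{i_0}}$ has finitely many preperiodic points of degree at most $D$. So $|\PrePer(\phi,L)|$ is bounded in this case as well.
\end{proof}

\section{Examples}\label{Eg}

The first example shows that the bound of Theorem \ref{thmA} has the right order of growth in $d$.

\begin{example}\label{ex1}
For $k\geq0$ let
$$\phi_k(z)=2^k\,\frac{z(z-1)\cdots(z-d+1)}{(z+1)(z+2)\cdots(z+d-1)}\in\QQ(z).$$
Each $\phi_k$ has degree $d$ and good reduction at all primes greater than $2d$. It fixes $0$ and $\infty$, so its $d$ zeros and $d$ poles are preperiodic. The multiplier at $\infty$ is $2^{-k}$. Hence the $\phi_k$ fall into infinitely many conjugacy classes, each with at least $2d$ rational preperiodic points.
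\end{example}

The second example shows that the bound of Theorem \ref{thmB} must grow at least like a power of $D$.

\begin{example}
For each integer $j$ choose an elliptic curve $E_j$ over $\QQ$ with invariant $j$. Let $\phi_j$ be the map of degree $4$ induced on the $x$-coordinate by duplication. It has potentially good reduction at every odd prime. Its postcritical set is $x(E_j[2])$, which determines $j$, so the maps $\phi_j$ are pairwise nonconjugate. The set $x(E_j[m])$ consists of at least $m^2/2$ preperiodic points, all rational over one field of degree at most $m^4$. For $K=\QQ$, $S=\{2,\infty\}$ and $D=m^4$, infinitely many classes therefore have at least $\sqrt D/2$ preperiodic points.
\end{example}

The last example shows that a bound independent of $K$, as in Theorem \ref{thmA}, requires an exceptional set.

\begin{example}
The map $z^d$ has good reduction at every finite place. It has at least $m+2$ preperiodic points over the field generated by the $m$-th roots of unity.
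\end{example}

\end{document}
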